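\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cst}{{\rm C}$^*$}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness of Cartan subalgebras]{Non-uniqueness of Cartan subalgebras for separable simple \cst-algebras}
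\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a separable, simple, non-elementary C$^*$-algebra has either no Cartan subalgebra or continuum many with pairwise non-homeomorphic spectra. The same dichotomy holds for C$^*$-diagonals in every separable C$^*$-algebra that is not of type I. No nuclearity or regularity assumption is made. In particular, the uniqueness problem for Cartan subalgebras has a negative answer for all such algebras, and no topologically free minimal action of a countably infinite group on a compact metrizable space is determined by its reduced crossed product. The proof uses central sequences to show that blowing up a recurrent orbit does not change the C$^*$-algebra.
\end{abstract}

\maketitle

\section{Introduction and main Results}\label{sec:intro}

Let $A$ be a separable \cst-algebra. By the work of Kumjian \cite{Kum86} and Renault \cite{Ren08}, choosing a Cartan subalgebra of $A$ amounts to presenting $A$ as the reduced \cst-algebra of a twisted, topologically principal \'etale groupoid. Two Cartan subalgebras are \emph{conjugate} if an automorphism of $A$ carries one onto the other. The uniqueness problem asks which algebras have exactly one conjugacy class, that is, which algebras remember the dynamical system from which they were built.

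For von Neumann algebras there are strong uniqueness theorems. The first is due to Ozawa and Popa \cite{OP10}. Popa and Vaes \cite{PV14} then proved uniqueness in $L^\infty(X,\mu)\rtimes\mathbb F_k$ for every free ergodic probability measure preserving action of a non-abelian free group.

For \cst-algebras the systematic study of the problem was begun by Li and Renault \cite{LR19}. Uniqueness holds for certain subhomogeneous algebras \cite{LR19,BR21}, and within a distinguished class of Cartan subalgebras for certain uniform Roe algebras \cite{LR19,WW20}. It fails for many classifiable algebras. To our knowledge it has remained open whether any separable, simple, non-elementary \cst-algebra has a unique Cartan subalgebra. Our main result is that none does (\cst-algebras need not be unital in this paper):

\begin{thm}\label{thm:main}
Let $A$ be a separable \cst-algebra with a Cartan subalgebra $D$. Assume one of the following.
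\begin{itemize}
\item[(i)] $A$ has a non-zero antiliminal ideal; for instance, $A$ is simple and non-elementary.
\item[(ii)] $D$ is a \cst-diagonal and $A$ is not of type {\rm I}.
\end{itemize}
Then $A$ has continuum many Cartan subalgebras whose spectra are pairwise non-homeomorphic. If $D$ is a \cst-diagonal, they can be chosen to be \cst-diagonals.
\end{thm}

In particular, $C(X)\rtimes_r\mathbb F_2$ has continuum many conjugacy classes of \cst-diagonals for every free minimal action with an invariant probability measure, although each of the associated II$_1$ factors has only one Cartan subalgebra up to unitary conjugacy. The new subalgebras even come from actions of the same group:

\begin{cor}\label{cor:actions}
Let a countably infinite group $\Gamma$ act minimally and topologically freely on a compact metrizable space $X$. Then there are continuum many minimal, topologically free actions of $\Gamma$, on pairwise non-homeomorphic compact metrizable spaces, whose reduced crossed products are all isomorphic to $C(X)\rtimes_r\Gamma$. Each is an extension of $\Gamma\curvearrowright X$ that is one-to-one outside a single orbit of $X$. They are free if $\Gamma\curvearrowright X$ is free.
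\end{cor}

Non-uniqueness in particular simple algebras has a long history; see \cite{Bla90,LR19,DPS21} and the references there. The closest earlier result that produces continuum many classes is the following theorem of Li \cite{Li22}.

\begin{thm}[Li]\label{thm:Li}
Let $A$ be a unital, stably finite, classifiable \cst-algebra with torsion-free $K_0$ and trivial $K_1$. Then $A$ has continuum many pairwise non-conjugate \cst-diagonals whose spectra are homeomorphic to the Menger curve.
\end{thm}

The usual way to prove such a result is to build a second model and to identify it with $A$ by a classification theorem, or to alter a Cartan subalgebra inside a tensor factor. Neither method is available for the crossed products by $\mathbb F_2$ above: they are not nuclear, and their II$_1$ factors are prime \cite{Oza06}.

Our replacement comes from the proof by Ando and Kirchberg \cite{AK16} that Kirchberg's central sequence algebra $F(A)$ \cite{Kir06} is non-commutative for every separable non-type I \cst-algebra $A$. Their point is that one need not look for central sequences in a tracial representation. A non-type I algebra has other representations with a great deal of asymptotic structure, and quasi-central approximate units, in the form of Kirchberg's $\sigma$-ideals, carry that structure back to the norm ultrapower. This is why $C^*_r(\mathbb F_2)$ has non-commuting central sequences although $L(\mathbb F_2)$ is full. We run this mechanism in the irreducible representation attached to a recurrent orbit. The resulting central sequences live in a larger algebra, and we use them to push that algebra back into $A$. This gives the following absorption theorem, from which Theorem \ref{thm:main} will be deduced. Free and recurrent points are defined in Definition \ref{def:free}.

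\begin{thm}\label{thm:absorb}
Let $D=C_0(X)$ be a Cartan subalgebra of a separable \cst-algebra $A$, let $x_0\in X$ be free and recurrent, and let $Z$ be a non-empty compact metrizable space. Then there are a \cst-algebra $A_Z\supset A$ and a Cartan subalgebra $D_Z=C_0(X_Z)$ of $A_Z$ containing $D$, with the following properties.
\begin{itemize}
\item[(i)] The induced map $X_Z\to X$ is one-to-one over the complement of the orbit of $x_0$, and its fibre over $x_0$ is the cone over $Z$.
\item[(ii)] The inclusion $A\to A_Z$ is approximately unitarily equivalent to an isomorphism.
\end{itemize}
\end{thm}

Several other ingredients are classical. Blowing up an orbit goes back to Denjoy and to Floyd \cite{Flo49}; for Cantor minimal systems, extensions of a similar kind and their crossed products are studied in \cite{DPS21}. We use excision of pure states \cite{AAP86}. Norm central sequences were extracted from an irreducible representation by Kishimoto, Ozawa and Sakai \cite{KOS03}. Lemma \ref{lem:shift} is a form of the cyclic shift argument familiar from stable uniqueness theorems such as that of Dadarlat \cite{Dad95}.

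\begin{rem}
Some hypothesis is needed in Theorem \ref{thm:main}, since commutative algebras and the compact operators have a unique Cartan subalgebra. Our construction changes the spectrum. So it does not recover Theorem \ref{thm:Li}, and it does not decide whether uniqueness can hold among Cartan subalgebras with Cantor spectrum. We also make no claim for a general non-type I algebra that has an essential type I ideal and no \cst-diagonal.
\end{rem}

\section{Preliminaries and notations}\label{sec:prelim}

\subsection{Central sequences and intertwining}
We fix a free ultrafilter $\omega$ on $\N=\{1,2,\dots\}$. The norm ultrapower of a \cst-algebra $B$ is written $B_\omega$, and $B$ is identified with the classes of constant sequences. We write $\cL(H)$ and $\cK(H)$ for the bounded and the compact operators on a Hilbert space $H$.

We need two standard results. The first is the one-sided form of Elliott's intertwining argument.

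\begin{prop}[{\cite[Proposition 2.3.5]{Ror02}}]\label{prop:intertwine}
Let $A\subset B$ be separable \cst-algebras. Suppose that there are unitaries $v_k$ in the unitization of $B$ such that
\[
\lim_k\|[v_k,a]\|=0\quad(a\in A),\qquad \lim_k\dist(v_k^*bv_k,A)=0\quad(b\in B).
\]
Then the inclusion $A\to B$ is approximately unitarily equivalent to an isomorphism.
\end{prop}

The second follows from the existence of quasi-central approximate units \cite{Arv77}, which may be chosen in the convex hull of any given approximate unit.

\begin{lemma}\label{lem:qc}
Let $\cF\subset\cL(H)$ be finite, let $e$ be a projection of finite rank, and let $\eta>0$. There is an operator $q$ of finite rank with $0\le q\le1$, $qe=e$, and $\|[q,T]\|<\eta$ for all $T\in\cF$.
\end{lemma}

\subsection{Cartan subalgebras}
\begin{definition}
A maximal abelian subalgebra $D$ of a \cst-algebra $A$ is a \emph{Cartan subalgebra} if it contains an approximate unit of $A$, there is a faithful conditional expectation $E\colon A\to D$, and the set
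\[
\cN=\{n\in A:\ nDn^*\cup n^*Dn\subset D\}
\]
of normalizers spans a dense subspace of $A$. It is a \emph{\cst-diagonal} if, in addition, every pure state of $D$ has a unique extension to a state of $A$.
\end{definition}

For the rest of the paper $A$ is separable and $D=C_0(X)$ is a Cartan subalgebra. We use the following facts from \cite{Kum86,Ren08}.

For $n\in\cN$ we have $n^*n\in D$. Put $\dom(n)=\{x:\ n^*n(x)>0\}$. There is a homeomorphism $\alpha_n\colon\dom(n)\to\dom(n^*)$ such that $dn=n(d\circ\alpha_n)$ for $d\in D$; here and below, $g\circ\alpha_n$ is taken to be $0$ outside $\dom(n)$. We have $\alpha_{mn}=\alpha_m\alpha_n$ and
\begin{equation}\label{eq:equiv}
E(n^*an)=n^*E(a)n\qquad(a\in A).
\end{equation}
The function $E(n)$ vanishes outside the fixed point set of $\alpha_n$. If $\alpha_n$ is the identity on its domain, then $n$ commutes with $D$ and hence lies in $D$. Finally, the germs of the maps $\alpha_n$ form a second countable \'etale groupoid, so countably many normalizers account for all germs.

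\begin{definition}\label{def:free}
The \emph{orbit} of $x\in X$ is the countable set of all points $\alpha_n(x)$ with $n\in\cN$ and $x\in\dom(n)$. The point $x$ is \emph{recurrent} if it is not isolated in its orbit. It is \emph{free} if every $\alpha_n$ that fixes $x$ is the identity near $x$.
\end{definition}

The set of free points is a union of orbits. It is comeagre, because the non-free points lie on the boundaries of countably many fixed point sets. All points are free if and only if $D$ is a \cst-diagonal \cite{Kum86,Ren08}.

For $x\in X$ let $\rho_x$ be the state $a\mapsto E(a)(x)$, with GNS space $H_x$ and cyclic vector $\xi_x$. Since $E$ is faithful, we may regard $A$ as a subalgebra of $\cL(\cH)$, where $\cH=\bigoplus_{x\in X}H_x$. The space $H_x$ is spanned by the vectors $n\xi_x$ with $x\in\dom(n)$, and $n\xi_x$ is an eigenvector of $D$ for the character $\alpha_n(x)$. Let a bounded function $g$ on $X$ act as the scalar $g(x')$ on the eigenspace of the character $x'$. This gives an embedding $\ell^\infty(X)\subset\cL(\cH)$ which extends that of $D$, leaves each $H_x$ invariant, and satisfies
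\begin{equation}\label{eq:cov}
gn=n(g\circ\alpha_n)\qquad(g\in\ell^\infty(X),\ n\in\cN).
\end{equation}

\begin{lemma}\label{lem:excise}
Let $x\in X$ be free.
\begin{itemize}
\item[(i)] For $a\in A$, we have $\|1_U(a-\rho_x(a))1_U\|\to0$ as $U$ decreases through the neighbourhoods of $x$.
\item[(ii)] For each $w$ in the orbit of $x$, the eigenspace of $D$ in $H_x$ for the character $w$ is one-dimensional.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume that $a=n\in\cN$. If $x\notin\dom(n)$, then $\rho_x(n)=0$ and $\|n1_U\|^2=\sup_U n^*n\to0$. If $\alpha_n(x)\ne x$, then $\rho_x(n)=0$ and $1_Un1_U=0$ for small $U$. If $\alpha_n(x)=x$, freeness gives $d\in D$, equal to $1$ near $x$, with $nd\in D$. Then $n1_U=E(n)1_U$ for small $U$, and $E(n)$ is continuous.

(ii) If $\alpha_n(x)=x$, then $n\xi_x=nd\xi_x\in\C\xi_x$, with $d$ as above. If $\alpha_m(x)=\alpha_n(x)=w$, it follows that $m^*n\xi_x\in\C\xi_x$. Hence $(mm^*)(w)\,n\xi_x=mm^*n\xi_x\in\C\,m\xi_x$.
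\end{proof}

\section{The blow-up of an orbit}\label{sec:blowup}

Fix a free recurrent point $x_0\in X$, with orbit $O$, and a non-empty compact metrizable space $Z$. Let
\[
Y=([0,1]\times Z)/(\{0\}\times Z)
\]
be the cone over $Z$, with vertex $o$. We call $s$ the \emph{height} of $[s,z]\in Y$, and we put $r\cdot[s,z]=[rs,z]$ for $r\in[0,1]$. Fix a metric on $Y$, and let $C=\{c\in C(Y):\ c(o)=0\}$.

By recurrence there are distinct points $x_1,x_2,\ldots\in O\setminus\{x_0\}$ converging to $x_0$. Choose pairwise disjoint, relatively compact open sets $V_j\ni x_j$ with $x_0\notin\overline{V_j}$, such that every neighbourhood of $x_0$ contains all but finitely many $V_j$. Choose a sequence $(s_j,z_j)\in(0,1]\times Z$ every tail of which is dense in $Y$, and functions $b_j\in C_c(V_j)$ with $0\le b_j\le1$ and $b_j(x_j)=s_j$. Define $f\colon X\to Y$ by
\[
f(x)=\begin{cases}[b_j(x),z_j]&(x\in V_j),\\ o&(x\notin\bigcup_jV_j).\end{cases}
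\]
Then $f$ is continuous on $X\setminus\{x_0\}$, we have $f(x_0)=o$, and every tail of the sequence $(f(x_j))_j$ is dense in $Y$. Let
\[
\varphi\colon C\to\ell^\infty(X),\qquad \varphi(c)=c\circ f .
\]

\begin{definition}\label{def:blowup}
Let $A_Z\subset\cL(\cH)$ be the \cst-algebra generated by $A$ and $\varphi(C)$. Let $D_Z\subset\ell^\infty(X)$ be the \cst-algebra generated by $D$ and the functions
\begin{equation}\label{eq:gen}
d\cdot(\varphi(c)\circ\alpha_n)\qquad(c\in C,\ n\in\cN,\ d\in C_0(\dom(n))).
\end{equation}
\end{definition}

The algebra $A_Z$ is separable. We have $\varphi(C)\subset D_Z$, since $\varphi(c)$ has compact support. We also have $D_Z\subset A_Z$, since $n^*\varphi(c)n=n^*n\cdot(\varphi(c)\circ\alpha_n)$ and $n^*nD$ is dense in $C_0(\dom(n))$. Each function \eqref{eq:gen} is continuous at every point of $X\setminus O$, and hence so is every element of $D_Z$.

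\begin{prop}\label{prop:cartan}
$D_Z$ is a Cartan subalgebra of $A_Z$. It is a \cst-diagonal if $D$ is one.
\end{prop}

\begin{proof}
Consider the set of $g\in\ell^\infty(X)$ such that $d\cdot(g\circ\alpha_n)\in D_Z$ for all $n\in\cN$ and $d\in C_0(\dom(n))$. It is a \cst-algebra, because every such $d$ is a product of two others. It contains $D$, and it contains the functions \eqref{eq:gen} because $\alpha_m\alpha_n=\alpha_{mn}$. So it contains $D_Z$.

By \eqref{eq:cov}, it follows that every $n\in\cN$ normalizes $D_Z$. Since $n=\lim nd_k$ for an approximate unit $(d_k)$ of $C_0(\dom(n))$, it also follows that the closed linear span of $\cN D_Z$ is a $*$-algebra. An approximate unit of $D$ is one for $D_Z$, so this span contains $D_Z$ as well as $A$. Therefore
\begin{equation}\label{eq:span}
A_Z=\overline{\operatorname{span}}\{ng:\ n\in\cN,\ g\in D_Z\}.
\end{equation}
Thus the normalizers of $D_Z$ span a dense subspace, and $D$ contains an approximate unit of $A_Z$.

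For $T\in\cL(\cH)$ define $E_Z(T)\in\ell^\infty(X)$ by $E_Z(T)(x)=\langle T\xi_x,\xi_x\rangle$. Then
\begin{equation}\label{eq:EZ}
E_Z(ag)=E(a)g\qquad(a\in A,\ g\in\ell^\infty(X)).
\end{equation}
By \eqref{eq:span}, $E_Z$ restricts to a conditional expectation of $A_Z$ onto $D_Z$. For $m,n\in\cN$ and $g\in D_Z$, equations \eqref{eq:equiv}, \eqref{eq:cov} and \eqref{eq:EZ} give
\[
E_Z(m^*ngm)=E(m^*nm)(g\circ\alpha_m)=m^*E(n)gm .
\]
Hence $E_Z(m^*Tm)=m^*E_Z(T)m$ for all $T\in A_Z$. If $T\in A_Z$ and $E_Z(T^*T)=0$, we conclude that $Tm\xi_x=0$ for all $m$ and $x$, so that $T=0$. Thus the expectation is faithful.

Let $T\in A_Z$ commute with $D$, and put $S=T-E_Z(T)$. If $x$ is free, then $S\xi_x\in\C\xi_x$ by Lemma \ref{lem:excise}(ii), and $S\xi_x\perp\xi_x$. So $E_Z(S^*S)\in D_Z$ vanishes at all free points. These include $O$ and are dense in $X$, while $E_Z(S^*S)$ is continuous at every point outside $O$. Hence $E_Z(S^*S)=0$ and $T\in D_Z$. Therefore $D_Z$ is maximal abelian.

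Finally, suppose that $D$ is a \cst-diagonal, and let $\psi$ be a state of $A_Z$ extending a character $\chi$ of $D_Z$. The restriction of $\chi$ to $D$ is evaluation at some $x\in X$, so $\psi|_A=\rho_x$. Since $D_Z$ lies in the multiplicative domain of $\psi$, we get $\psi(ng)=\rho_x(n)\chi(g)$. By \eqref{eq:span} this determines $\psi$.
\end{proof}

Let $X_Z$ be the spectrum of $D_Z$, and let $p\colon X_Z\to X$ be dual to the inclusion $D\subset D_Z$. Let $\tilde f\colon X_Z\to Y$ be the continuous map determined by $c(\tilde f(\chi))=\chi(\varphi(c))$ for $c\in C$.

\begin{prop}\label{prop:fibre}
The map $p$ is surjective, and it is one-to-one over $X\setminus O$. We have $\tilde f=f\circ p$ outside $p^{-1}(x_0)$, and $\tilde f$ maps $p^{-1}(x_0)$ homeomorphically onto $Y$.
\end{prop}

\begin{proof}
Evaluation at $x$ is a point of $p^{-1}(x)$, so $p$ is surjective. Let $p(\chi)=x$. If $d\in D$ and $d(x)=1$, then $\chi(g)=\chi(gd)$ for $g\in D_Z$. Shrinking the support of $d$, we see that $\chi(g)$ depends only on the germ of $g$ at $x$, and that $\chi(g)=g(x)$ if $g$ is continuous at $x$. This proves all assertions except the last.

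A function \eqref{eq:gen} is continuous at $x_0$ unless $\alpha_n(x_0)=x_0$. In that case it agrees with $d\varphi(c)$ near $x_0$, because $x_0$ is free. So a character over $x_0$ is determined by its restriction to $\varphi(C)$; that is, $\tilde f$ is injective on the compact set $p^{-1}(x_0)$. Given $y\in Y$, choose a subsequence of $(x_j)$ along which $f(x_j)\to y$. Any weak$^*$ cluster point of the corresponding evaluations is a character $\chi$ with $p(\chi)=x_0$ and $\tilde f(\chi)=y$.
\end{proof}

\begin{ex}\label{ex:crossed}
Let a countable group $\Gamma$ act topologically freely on a compact metrizable space $X$. Then $D=C(X)$ is a Cartan subalgebra of $A=C(X)\rtimes_r\Gamma$ \cite{Ren08}. The canonical unitaries $u_\gamma$ normalize $D_Z$, so $\Gamma$ acts on $X_Z$ and $p$ is equivariant. By \eqref{eq:span}, the elements $u_\gamma g$ with $g\in D_Z$ span a dense subspace of $A_Z$. By \eqref{eq:EZ}, the faithful expectation $E_Z$ annihilates them whenever $\gamma\neq1$. Hence $A_Z\cong C(X_Z)\rtimes_r\Gamma$.
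\end{ex}

\section{Proof of the Main Theorem}

\subsection{Reduction to the absorption theorem}
Propositions \ref{prop:cartan} and \ref{prop:fibre} establish everything in Theorem \ref{thm:absorb} except part (ii). In this subsection we assume part (ii) and deduce Theorem \ref{thm:main}. For this we must find a suitable point $x_0$, and we must tell the spaces $X_Z$ apart. Recall that a \cst-algebra is antiliminal if it has no non-zero commutative hereditary subalgebra \cite[Section 6.1]{Ped79}.

\begin{lemma}\label{lem:point}
Under either hypothesis of Theorem \ref{thm:main}, the space $X$ contains a free recurrent point.
\end{lemma}

\begin{proof}
(i) Let $I$ be a non-zero antiliminal ideal. If $I\cap D=\{0\}$, the quotient map $A\to A/I$ is isometric on $D$. Lemma \ref{lem:excise}(i) then gives $\rho_x(a)=0$ for all $a\in I$ and all free $x$. So $E(I)=\{0\}$, contradicting faithfulness. Thus $I\cap D=C_0(X_I)$ for a non-empty open set $X_I$.

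For $V$ in a countable base of $X$, let $R_V$ be the set of $x\in V$ whose orbit meets $V$ only in $x$. It is relatively closed in $V$, and every non-recurrent point belongs to some $R_V$. Suppose that no point of $X_I$ is both free and recurrent. By the Baire category theorem, some $R_V\cap X_I$ contains a non-empty open set $W$. For $d,d'\in C_0(W)$ and $n\in\cN$, the map $\alpha_{dnd'}$ is the identity on its domain, so $dnd'\in D$. Hence the hereditary subalgebra of $I$ generated by $C_0(W)$ is commutative, which is a contradiction.

(ii) All points are free. We assume that none is recurrent and show that $A$ is of type I. Let $\sigma$ be an irreducible representation of $A$. Then $\ker\sigma\cap D=C_0(X\setminus X_\sigma)$, where $X_\sigma$ is a non-empty closed union of orbits.

If $d,d'\in D$ do not vanish identically on $X_\sigma$, irreducibility gives $n\in\cN$ with $\sigma(dnd')\ne0$. Thus $\dom(dnd')$ meets $X_\sigma$. It follows that any two non-empty relatively open subsets of $X_\sigma$ meet a common orbit. By the Baire category theorem, some $x\in X_\sigma$ has dense orbit in $X_\sigma$. Since $x$ is isolated in its orbit, it is isolated in $X_\sigma$.

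The operator $e=\sigma(d)$ is therefore the same non-zero projection for all $d\in D$ with $d(x)=1$ and sufficiently small support. Lemma \ref{lem:excise}(i) gives $e\sigma(a)e=\rho_x(a)e$ for all $a\in A$, so $e$ has rank one. Thus the image of every irreducible representation contains the compact operators, and $A$ is of type I.
\end{proof}

For a non-empty set $S\subset\N$, let $Z(S)\subset\prod_{k\in S}[0,1]^k$ consist of the points having at most one non-zero component. This is a one-point union of cubes. It is compact, metrizable, connected and locally connected. The open cubes $(0,1)^k$, $k\in S$, are open in $Z(S)$ and have dense union.

The space $X$ may already contain copies of every compact metrizable space. So we distinguish the blow-ups by a counting argument.

\begin{prop}\label{prop:count}
A given topological space $T$ is homeomorphic to $X_{Z(S)}$ for only countably many sets $S$.
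\end{prop}

\begin{proof}
We may assume that $T$ is second countable. Fix a countable base $\cB$ of $T$ that is closed under finite unions. Call $W\subset T$ \emph{distinguished} if there are $U,U_1,U_2\in\cB$ such that $W$ is the only connected component of $U$ meeting both $U_1$ and $U_2$. There are only countably many distinguished sets. Put
\[
\Sigma(W)=\{k\in\N:\ W\text{ has an open subset homeomorphic to }\R^{k+1}\}.
\]
It suffices to show that if $T\cong X_Z$ with $Z=Z(S)$, then $S=\Sigma(W)$ for some distinguished $W$.

Identify $T$ with $X_Z$, and let $\Omega=\tilde f^{-1}(Y\setminus\{o\})$. On this open set, $\tilde f$ has continuous coordinates $\eta\colon\Omega\to(0,1]$ and $\zeta\colon\Omega\to Z$. By Proposition \ref{prop:fibre}, $\Omega$ is the disjoint union of
\[
F=\Omega\cap p^{-1}(x_0)\cong(0,1]\times Z
\]
and the sets
\[
\Omega_j=\Omega\cap p^{-1}(V_j)=\Omega\cap p^{-1}(\operatorname{supp}b_j)\qquad(j\in\N).
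\]
Each $\Omega_j$ is open and closed in $\Omega$, and $\zeta$ is constant on it. Hence a connected subset of $\Omega$ on which $\zeta$ is not constant lies in $F$.

The set $\{1\}\times Z\subset F$ is compact. So there are $U\in\cB$ and $\delta\in(0,1)$ such that $U\subset\Omega$ and $U$ contains the connected set $F_\delta=(1-\delta,1]\times Z\subset F$. Choose neighbourhoods $U_1,U_2\in\cB$ of two distinct points of $\{1\}\times Z$ that are contained in $\{\eta>1-\delta\}$ and satisfy $\zeta(U_1)\cap\zeta(U_2)=\emptyset$. A component of $U$ meeting both $U_1$ and $U_2$ lies in $F$. It therefore meets $F_\delta$, and so contains $F_\delta$. Thus the component $W$ of $U$ containing $F_\delta$ is distinguished.

The set $W$ is a component of $U\cap F$, so it is open in the locally connected space $F$. Since $W\supset F_\delta$, we have $S\subset\Sigma(W)$. Conversely, every non-empty open subset of $W$ meets $(0,1)\times(0,1)^k$ for some $k\in S$. Invariance of domain gives $\Sigma(W)\subset S$.
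\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $x_0$ by Lemma \ref{lem:point}. By Theorem \ref{thm:absorb}, for every non-empty $S\subset\N$ there is an isomorphism $A_{Z(S)}\to A$. It carries $D_{Z(S)}$ onto a Cartan subalgebra of $A$ with spectrum $X_{Z(S)}$. By Proposition \ref{prop:cartan}, this subalgebra is a \cst-diagonal if $D$ is one. By Proposition \ref{prop:count}, the spaces $X_{Z(S)}$ represent continuum many homeomorphism types.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:actions}]
The algebra $A=C(X)\rtimes_r\Gamma$ is unital, infinite-dimensional and simple \cite{AS94}, so Lemma \ref{lem:point} applies. By Example \ref{ex:crossed} and Theorem \ref{thm:absorb},
\[
C(X_{Z(S)})\rtimes_r\Gamma\cong A .
\]
Since $A$ is simple, the action on $X_{Z(S)}$ is minimal. A point lying over a point with trivial stabilizer has trivial stabilizer. So the action is topologically free, and it is free if the action on $X$ is. The remaining assertions follow from Propositions \ref{prop:fibre} and \ref{prop:count}.
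\end{proof}

\subsection{The orbit representation inside the ultrapower}
We return to the setting of \S\ref{sec:blowup}, with $Z$ arbitrary. Write $H=H_{x_0}$, $\xi=\xi_{x_0}$ and $\rho=\rho_{x_0}$. Let $\pi$ be the representation of $A_Z$ on the invariant subspace $H\subset\cH$.

For each $w\in O$ choose $n_w\in\cN$ such that $\alpha_{n_w}(x_0)=w$ and $n_w^*n_w=1$ near $x_0$. We take $n_{x_0}$ to be a positive element of $D$. By Lemma \ref{lem:excise}(ii), the vectors $\delta_w=n_w\xi$ form an orthonormal basis of $H$. Let $e_{ww'}\in\cK(H)$ be the corresponding matrix units, and put $e=e_{x_0x_0}$. Note that
\[
\pi(\varphi(c))\delta_w=c(f(w))\delta_w,\qquad\text{and in particular}\qquad \pi(\varphi(c))e=0 .
\]

The elements of the ultrapower that are concentrated at $x_0$ form the \cst-algebra
\[
P=\{u\in(A_Z)_\omega:\ du=u=ud\text{ for all }d\in D\text{ equal to }1\text{ near }x_0\}.
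\]
Since $\varphi(C)$ commutes with $D$, we have $\varphi(C)P\subset P$.

\begin{prop}\label{prop:Theta}
There is a $*$-homomorphism $\Theta\colon\cK(H)\otimes P\to(A_Z)_\omega$ such that, for $T\in\cK(H)$, $u\in P$, $a\in A$ and $c\in C$,
\begin{align}
\Theta(e\otimes u)&=u,\label{eq:T0}\\
a\,\Theta(T\otimes u)&=\Theta(\pi(a)T\otimes u),\label{eq:T1}\\
\varphi(c)\,\Theta(T\otimes u)&=\Theta\bigl(\pi(\varphi(c))T\otimes u+eT\otimes\varphi(c)u\bigr).\label{eq:T2}
\end{align}
\end{prop}

\begin{proof}
Let $u,u'\in P$ and $a\in A$. For every $d\in D$ with $0\le d\le1$ and $d=1$ near $x_0$, we have $uau'=u(dad)u'$. Shrinking the support of $d$ and using Lemma \ref{lem:excise}(i), we get
\begin{equation}\label{eq:uau}
uau'=\rho(a)uu'.
\end{equation}
In particular, $un_w^*n_{w'}u'$ equals $uu'$ if $w=w'$ and $0$ otherwise. So
\[
\Theta(e_{ww'}\otimes u)=n_wun_{w'}^*
\]
defines compatible $*$-homomorphisms on the matrix algebras over $P$ indexed by finite subsets of $O$. These extend to $\cK(H)\otimes P$, and \eqref{eq:T0} is clear.

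It suffices to check the other two identities for $T=e_{ww'}$. By \eqref{eq:uau}, $\|bu\|=\|\pi(b)\xi\|\,\|u\|$ for all $b\in A$. Applying this to $an_w$ minus a finite partial sum, we obtain the norm convergent expansion
\[
an_wu=\sum_{w''\in O}\langle\pi(a)\delta_w,\delta_{w''}\rangle\,n_{w''}u .
\]
This gives \eqref{eq:T1}.

If $g\in\ell^\infty(X)$ is continuous at $x_0$, then $gu=g(x_0)u$ in $\cL(\cH)_\omega$. Indeed, $u=du$ for $d$ as above, and $\|(g-g(x_0))d\|$ can be made arbitrarily small. For $w\ne x_0$, the function $\varphi(c)\circ\alpha_{n_w}$ is continuous at $x_0$. So \eqref{eq:cov} gives
\[
\varphi(c)n_wu=c(f(w))\,n_wu .
\]
For $w=x_0$ we have $\varphi(c)n_wu=\varphi(c)u=n_w\varphi(c)u$. These two formulas give \eqref{eq:T2}.
\end{proof}

Identity \eqref{eq:T1} shows that $\Theta(q\otimes u)$ almost commutes with a finite subset of $A$ as soon as $q$ is sufficiently quasi-central. Thus every element of $P$ can be spread along the orbit to a central sequence. We now use recurrence to produce matrices in $P$.

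Given $t_1,\dots,t_N\in Y$, not necessarily distinct, and $c\in C$, put
\[
\Lambda_c(y)=\diag\bigl(c(y),c(t_1),\dots,c(t_N)\bigr)\in M_{N+1}\qquad(y\in Y).
\]
We regard $\Lambda_c$ as a multiplier of $M_{N+1}\otimes C$. The matrix units of $M_{N+1}$ are written $\epsilon_{ii'}$, with $0\le i,i'\le N$.

\begin{prop}\label{prop:kappa}
For all $t_1,\dots,t_N\in Y$ there is a $*$-homomorphism $\kappa\colon M_{N+1}\otimes C\to P$ such that, for $c\in C$ and $l\in M_{N+1}\otimes C$,
\begin{align}
\varphi(c)\,\kappa(l)&=\kappa(\Lambda_cl),\label{eq:K1}\\
\varphi(c)-\kappa(\epsilon_{00}\otimes c)&\in A_\omega.\label{eq:K2}
\end{align}
\end{prop}

\begin{proof}
Fix $k\in\N$. Choose distinct indices $j_1,\dots,j_N\ge k$ such that $f(x_{j_i})$ is at distance less than $1/k$ from $t_i$. Put $m_0=n_{x_0}$ and $m_i=n_{x_{j_i}}$ for $i\ge1$. Choose an open neighbourhood $U_k$ of $x_0$ so small that:
\begin{itemize}
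\item $m_i^*m_i=1$ on $U_k$ for all $i$;
\item the sets $\alpha_{m_i}(U_k)$, $0\le i\le N$, are pairwise disjoint;
\item for $i\ge1$, the set $\alpha_{m_i}(U_k)$ lies in $V_{j_i}$, and $f$ maps it into the $1/k$-ball around $t_i$.
\end{itemize}
We also arrange that the sets $U_k$ shrink to $x_0$ as $k\to\infty$.

Let $\varphi_k(c)$ be the product of $\varphi(c)$ with the indicator function of the union of those $V_j$ that are contained in $U_k$. Only finitely many $V_j$ are omitted, so
\begin{equation}\label{eq:tail}
\varphi(c)-\varphi_k(c)\in D .
\end{equation}
Thus $\varphi_k\colon C\to D_Z$ is a $*$-homomorphism. By the first two conditions on $U_k$, the operator $1_{U_k}m_i^*m_{i'}1_{U_k}$ equals $1_{U_k}$ if $i=i'$ and $0$ otherwise. Hence
\[
\kappa_k(\epsilon_{ii'}\otimes c)=m_i\varphi_k(c)m_{i'}^*
\]
defines a $*$-homomorphism $\kappa_k\colon M_{N+1}\otimes C\to A_Z$.

Let $\kappa(l)$ be the class of the sequence $(\kappa_k(l))_k$. The range of $\kappa_k$ is supported, on both sides, on $\bigcup_i\alpha_{m_i}(U_k)$. These sets shrink to $x_0$, so $\kappa(l)\in P$.

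For $l=\epsilon_{ii'}\otimes c'$ with $i\ge1$, equation \eqref{eq:K1} follows from the third condition on $U_k$ and the continuity of $c$. For $i=0$ it follows from $\varphi(c)\varphi_k(c')=\varphi_k(cc')$. Finally, $\kappa_k(\epsilon_{00}\otimes c)=\varphi_k(c)$, so \eqref{eq:tail} gives \eqref{eq:K2}.
\end{proof}

By \eqref{eq:K2}, only the corner entry $c(y)$ of $\Lambda_c(y)$ keeps $\varphi(c)$ out of $A_\omega$. The next lemma removes that entry by a unitary conjugation. This is where the contractibility of the cone is used.

\begin{lemma}\label{lem:shift}
Let $\cG\subset C$ be finite and let $\varepsilon>0$. There are $t_1,\dots,t_N\in Y$ and a self-adjoint element $h\in M_{N+1}\otimes C$ such that
\[
\bigl\|\exp(-ih(y))\,\Lambda_c(y)\,\exp(ih(y))-\Lambda_c(o)\bigr\|\le6\varepsilon\qquad(y\in Y,\ c\in\cG).
\]
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $|c(y)-c(y')|\le\varepsilon$ whenever $c\in\cG$ and $\dist(y,y')\le\delta$. Choose $m\in\N$ such that $\dist(r\cdot y,r'\cdot y)\le\delta$ for all $y\in Y$ whenever $|r-r'|\le1/m$. Choose a finite set $R\subset Y$ and a partition of unity $(\theta_t)_{t\in R}$ on $Y$ such that $\theta_t$ vanishes outside the $\delta$-ball around $t$.

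Let $t_1,\dots,t_N$ consist of $m$ copies of $R$. Correspondingly,
\[
\C^{N+1}=\C\oplus\ell^2(R)\oplus\dots\oplus\ell^2(R),
\]
with summands numbered $0,\dots,m$. Put $y_l=(1-l/m)\cdot y$, so that $y_0=y$ and $y_m=o$. Let $\eta_0(y)$ be the vector $1$ in the summand $\C$. For $l\ge1$, let $\eta_l(y)$ be the unit vector $(\theta_t(y_l)^{1/2})_{t\in R}$ in the $l$-th summand. These vectors are the columns of an isometry $V(y)\colon\C^{m+1}\to\C^{N+1}$ that depends continuously on $y$.

Fix $c\in\cG$, and put
\[
\Delta=\diag(c(y_0),c(y_1),\dots,c(y_m)),\qquad \Delta'=\diag(0,c(y_1),\dots,c(y_m)).
\]
The vector $(\Lambda_c(y)-c(y_l))\eta_l(y)$ has norm at most $\varepsilon$ and lies in the $l$-th summand. The same holds with $\bar c$ in place of $c$. Therefore, writing $V=V(y)$,
\begin{equation}\label{eq:almost}
\|\Lambda_c(y)V-V\Delta\|\le\varepsilon,\qquad \|V^*\Lambda_c(y)-\Delta V^*\|\le\varepsilon .
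\end{equation}

Let $\tau\in M_{m+1}$ be a self-adjoint matrix such that $\exp(i\tau)$ is the cyclic shift taking the $l$-th basis vector to the $(l-1)$-th, with indices modulo $m+1$. Let $\chi(y)$ be the minimum of $1$ and $m$ times the height of $y$. Define
\[
h(y)=\chi(y)\,V(y)\tau V(y)^* .
\]
Then $h$ is continuous and $h(o)=0$. With $W=\exp(i\chi(y)\tau)$, we have
\[
\exp(ih(y))=1+V(W-1)V^* .
\]
Also $\Lambda_c(o)=\Lambda_c(y)-c(y)\epsilon_{00}$, and $\epsilon_{00}$ is the projection onto the first column of $V$. So by \eqref{eq:almost}, the matrix
\[
\Lambda_c(y)\exp(ih(y))-\exp(ih(y))\Lambda_c(o)
\]
is within $4\varepsilon$ of $V(\Delta W-W\Delta')V^*$. It remains to show that $\|W^*\Delta W-\Delta'\|\le2\varepsilon$.

If $\chi(y)=1$, then $W^*\Delta W=\diag(c(y_m),c(y_0),\dots,c(y_{m-1}))$. This is within $\varepsilon$ of $\Delta'$, because $c(y_m)=0$ and $|c(y_{l-1})-c(y_l)|\le\varepsilon$. If $\chi(y)<1$, every $y_l$ has height less than $1/m$ and so lies within $\delta$ of $o$. Then $\|\Delta\|\le\varepsilon$ and $\|\Delta'\|\le\varepsilon$.
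\end{proof}

\subsection{Proof of Theorem \ref{thm:absorb}}
We combine the three preceding results with a quasi-central cut-off.

\begin{prop}\label{prop:unitary}
Let $\cF\subset A$ and $\cG\subset C$ be finite, and let $\varepsilon>0$. There is a unitary $v$ in the unitization of $A_Z$ such that
\[
\|[v,a]\|<2\varepsilon\quad(a\in\cF),\qquad \dist(v^*\varphi(c)v,A)<8\varepsilon\quad(c\in\cG).
\]
\end{prop}

\begin{proof}
Take $t_1,\dots,t_N$ and $h$ from Lemma \ref{lem:shift}, and then $\kappa$ from Proposition \ref{prop:kappa}. Put
\[
J=\cK(H)\otimes M_{N+1}\otimes C,\qquad \Psi=\Theta\circ(\mathrm{id}\otimes\kappa)\colon J\to(A_Z)_\omega .
\]
For $a\in A$ and $c\in C$, define multipliers of $J$ by
\[
L_a=\pi(a)\otimes1,\qquad L_{\varphi(c)}=\pi(\varphi(c))\otimes1+e\otimes\Lambda_c .
\]
Let $b$ denote $a$ or $\varphi(c)$. By \eqref{eq:T1}, \eqref{eq:T2} and \eqref{eq:K1}, we have $b\Psi(j)=\Psi(L_bj)$ for all $j\in J$. Taking adjoints gives $\Psi(j)b=\Psi(jL_b)$.

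By Lemma \ref{lem:qc} there is a positive contraction $q\in\cK(H)$ with $qe=e$ and
\[
\|[q,T]\|\,\|h\|\le\varepsilon\qquad\bigl(T\in\pi(\cF)\cup\pi(\varphi(\cG))\bigr).
\]
Put
\[
u=\exp(i\,q\otimes h)\in1+J,\qquad \mathbf v=\exp\bigl(i\Psi(q\otimes h)\bigr)=1+\Psi(u-1).
\]
Then
\begin{equation}\label{eq:conj}
\mathbf v^*b\mathbf v-b=\Psi(u^*L_bu-L_b).
\end{equation}
For $T\in\pi(\cF)\cup\pi(\varphi(\cG))$ we have
\begin{equation}\label{eq:comm}
\|[u,T\otimes1]\|\le\|[q\otimes h,T\otimes1]\|\le\varepsilon .
\end{equation}
In particular, $\|\mathbf v^*a\mathbf v-a\|\le\varepsilon$ for $a\in\cF$.

Let $c\in\cG$. Since $qe=e=eq$, the unitary $u$ commutes with $e\otimes1$, and $u(e\otimes1)=e\otimes\exp(ih)$. So by \eqref{eq:comm}, the element $u^*L_{\varphi(c)}u-L_{\varphi(c)}$ is within $\varepsilon$ of
\[
e\otimes\bigl(\exp(-ih)\Lambda_c\exp(ih)-\Lambda_c\bigr).
\]
By Lemma \ref{lem:shift}, this in turn is within $6\varepsilon$ of $-e\otimes\epsilon_{00}\otimes c$. Now \eqref{eq:conj} and \eqref{eq:T0} give
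\[
\bigl\|\mathbf v^*\varphi(c)\mathbf v-\bigl(\varphi(c)-\kappa(\epsilon_{00}\otimes c)\bigr)\bigr\|\le7\varepsilon .
\]
By \eqref{eq:K2}, the element $\mathbf v^*\varphi(c)\mathbf v$ is therefore within $7\varepsilon$ of $A_\omega$.

Represent $\Psi(q\otimes h)$ by a bounded sequence of self-adjoint elements $g_k\in A_Z$. For all $k$ in a suitable member of $\omega$, the unitary $v=\exp(ig_k)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absorb}]
Let $A_Z$ and $D_Z$ be as in Definition \ref{def:blowup}. By Propositions \ref{prop:cartan} and \ref{prop:fibre}, $D_Z$ is a Cartan subalgebra of $A_Z$ and (i) holds.

Apply Proposition \ref{prop:unitary} with $\varepsilon=1/k$, and with increasing finite sets whose unions are dense in $A$ and in $C$. We obtain unitaries $v_k$ in the unitization of $A_Z$ such that
\[
\|[v_k,a]\|\to0\quad(a\in A),\qquad \dist(v_k^*\varphi(c)v_k,A)\to0\quad(c\in C).
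\]
The set of $b\in A_Z$ with $\dist(v_k^*bv_k,A)\to0$ is a \cst-subalgebra containing $A$ and $\varphi(C)$. It is therefore all of $A_Z$, and Proposition \ref{prop:intertwine} gives (ii).
\end{proof}

\end{document}
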